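\documentclass{amsart}
\usepackage{amssymb,amsthm,amsmath,enumitem,hyperref}

\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{conjecture}[proposition]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}

\DeclareMathOperator{\Fill}{Fill}
\DeclareMathOperator{\FV}{FV}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\dist}{d}
\newcommand{\Mass}{\mathbf{M}}
\newcommand{\Ib}{\mathbf{I}}
\newcommand{\Rb}{\mathbb{R}}
\newcommand{\Zb}{\mathbb{Z}}
\newcommand{\Hb}{\mathbb{H}}
\newcommand{\Sb}{\mathbb{S}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Xc}{\mathcal{X}}
\newcommand{\res}{\mathbin{\llcorner}}
\newcommand{\abs}[1]{\left|#1\right|}
\newcommand{\norm}[1]{\left\|#1\right\|}
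\newcommand{\ip}[1]{\left\langle #1\right\rangle}

\begin{document}

\title[The isoperimetric gap in Hadamard spaces]{The isoperimetric gap in Hadamard spaces and coarse expansion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The isoperimetric gap conjecture predicts that in a Hadamard space, cycles of dimension at least the asymptotic rank satisfy a linear filling inequality. In this paper we show that for general Hadamard spaces the conjecture is false, but only by logarithmic factors. We construct a proper Gromov hyperbolic Hadamard space in which, for every $k\geq 2$, there are $k$-cycles of mass at most $v$ whose fillings have mass at least of order $v\log\log v$. By adapting an expansion argument of Wang--Zimmer, we show that this is the worst possible behavior in a Gromov hyperbolic Hadamard space. We also prove that in every Hadamard space of asymptotic rank at most $k$, a $k$-cycle of mass $v$ has a filling of mass $O(v(\log v)^{2k+2})$.
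\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A basic problem in non-positive curvature is to understand how the rank of a space controls its isoperimetric inequalities. Given a Hadamard space $X$ (a complete CAT(0) space) and an integral $k$-cycle $Z$ in $X$, let $\Fill(Z)$ be the infimal mass of an integral current with boundary $Z$, and let
$$
\FV_{k+1}(v):=\sup\{\Fill(Z) : \Mass(Z)\leq v\}.
$$
One always has $\FV_{k+1}(v)\leq Cv^{1+1/k}$~\cite{Wen05}. The following conjecture goes back to Gromov's discussion of cocompact spaces~\cite[Section 6.B]{Gro93}. For the general formulation see~\cite{LSU}.

\begin{conjecture}[Isoperimetric gap]\label{conj}
If $k\geq 1$ and $X$ is a Hadamard space of asymptotic rank at most $k$, then there exists $C>0$ such that $\FV_{k+1}(v)\leq Cv$ for all $v$.
\end{conjecture}

When $k=1$ the hypothesis means that $X$ is Gromov hyperbolic~\cite{Wen11}, and the conjecture is the classical linear inequality for loops. For $k\geq 2$ there are a number of partial results.
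\begin{itemize}
\item Lang~\cite{Lan00} proved linear inequalities in all dimensions for hyperbolic groups, and Leuzinger~\cite{Leu14} proved the conjecture for symmetric spaces.
\item Wenger~\cite{Wen11} proved that $\FV_{k+1}(v)=o(v^{1+1/k})$ in the full generality of the conjecture. Goldhirsch--Lang~\cite{GL23} obtained a linear inequality in proper spaces for cycles with controlled density.
\item In rank two, Dru\c{t}u--Lang--Papasoglu--Stadler~\cite{DLPS} filled Lipschitz $2$-spheres with exponent $1+\epsilon$. Lang--Stadler--Urech~\cite{LSU} obtained this exponent for general cycles when $X$ has finite asymptotic Nagata dimension.
\item Recently, Peteranderl~\cite{Pet26} proved the linear inequality in every rank, again when $X$ has finite asymptotic Nagata dimension.
\end{itemize}

In this paper we show that Conjecture~\ref{conj} fails for every $k\geq 2$, already in rank one, and we determine exactly how badly it can fail in rank one. We also show that in every rank it holds up to a power of $\log v$.

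\subsection{A counterexample} Our main result is the following.

\begin{theorem}[see Section~\ref{sec:example}]\label{thm:example}
There exists a proper Hadamard space $X$ with the following properties:
\begin{enumerate}
\item $X$ is quasi-isometric to a proper ${\rm CAT}(-1)$ space. In particular, $X$ is Gromov hyperbolic.
\item For every $k\geq 2$ there exists $c>0$ such that
$$
\FV_{k+1}(v)\geq c\,v\log\log v
$$
for all sufficiently large $v$.
\end{enumerate}
\end{theorem}

\begin{corollary}
For every $k\geq 2$ and $1\leq n\leq k$, Conjecture~\ref{conj} fails for a proper Hadamard space of asymptotic rank $n$.
\end{corollary}

\begin{proof}
Glue $\Rb^n$ to $X$ at a point. The resulting space has asymptotic rank $n$ and has a $1$-Lipschitz retraction onto $X$.
\end{proof}

So the dimension hypothesis in~\cite{Pet26} cannot simply be dropped. Also, complete ${\rm CAT}(-1)$ spaces satisfy linear inequalities in all dimensions~\cite{Wen06}, which gives another consequence.

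\begin{corollary}
For $k\geq 2$, the linear filling inequality for $k$-cycles is not a quasi-isometry invariant of proper Hadamard spaces.
\end{corollary}

The space in Theorem~\ref{thm:example} is far from cocompact and is not a manifold. It says nothing about Conjecture~\ref{conj} under either of those additional assumptions.

\subsection{Upper bounds} The rate in Theorem~\ref{thm:example} is optimal.

\begin{theorem}[see Section~\ref{sec:hyperbolic}]\label{thm:hyperbolic}
For any $k\geq 2$ and $\delta\geq 0$ there exists $C>0$ such that: if $X$ is a $\delta$-hyperbolic Hadamard space, then
$$
\FV_{k+1}(v)\leq Cv\log\log(v+e^e)
$$
for all $v>0$.
\end{theorem}

In higher rank we obtain a polylogarithmic loss, with no assumption of properness or finite dimensionality.

\begin{theorem}[see Section~\ref{sec:any rank}]\label{thm:any rank}
If $k\geq 2$ and $X$ is a Hadamard space of asymptotic rank at most $k$, then there exists $C>0$ such that
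$$
\FV_{k+1}(v)\leq Cv(\log v)^{2k+2}
$$
for all $v\geq 2$.
\end{theorem}

To our knowledge, the best previous bound in this generality was Wenger's $o(v^{1+1/k})$. We do not claim that the exponent $2k+2$ is optimal.

\subsection{Coarse expansion} Our starting point is an argument of Wang--Zimmer~\cite{WZ24}. They consider metrics on $M\times(0,1]$ in which vectors tangent to $M$ are stretched at a definite rate as one approaches the boundary. Pushing a loop a fixed distance inward then removes a fixed fraction of its length. The costs of the successive pushes add up to a linear isoperimetric inequality, and Gromov hyperbolicity follows.

In a Gromov hyperbolic Hadamard space the distance spheres expand in the same way, but only coarsely. Pushing inward by $T$ collapses paths of length $e^{cT}$ to bounded sets, yet it need not shorten small vectors. For loops this makes no difference, since a loop can be straightened. To straighten a $k$-cycle of mass $v$ we have to give up a factor $\log v$ in the Lipschitz constant. Pushing by $T\asymp\log\log v$ pays for this factor, and Theorem~\ref{thm:hyperbolic} follows.

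The counterexample is designed to make this loss unavoidable. We start with an exponentially expanding cone over a closed hyperbolic $k$-manifold and place over it a flat bundle of Hilbert spaces which expands only linearly. Then:
\begin{itemize}
\item the total space is a Hadamard space,
\item it has a convex subset whose fibers are uniformly bounded, so that this subset inherits Gromov hyperbolicity from the cone, and
\item a calibration shows that every cycle in the class of a section has large volume in the fiber directions, so that pushing inward gains very little.
\end{itemize}
The second point is the heart of the construction.

\subsection{Outline of paper} Section~\ref{sec:prelim} collects background. We prove Theorem~\ref{thm:hyperbolic} in Section~\ref{sec:hyperbolic} and Theorem~\ref{thm:any rank} in Section~\ref{sec:any rank}.

The remaining sections are independent of these two. In Section~\ref{sec:Hilbert} we describe the fiber of the bundle, in Section~\ref{sec:cone} we construct the total space, and in Section~\ref{sec:convex} we find the convex subset. In Section~\ref{sec:example} we prove Theorem~\ref{thm:example}.

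\section{Preliminaries}\label{sec:prelim}

\subsection{Notation and conventions}
\begin{enumerate}
\item $B(x,t)$ is the closed ball of radius $t$ about $x$.
\item $C_m$ denotes a positive constant which depends only on the dimension $m$ and may change from line to line.
\item A geodesic space is \emph{$\delta$-hyperbolic} if its geodesic triangles are $\delta$-slim.
\item The \emph{asymptotic rank} of a Hadamard space is the supremum of the $n$ for which $\Rb^n$ embeds isometrically in one of its asymptotic cones.
\end{enumerate}

\subsection{Barycenters} Our reference for CAT(0) spaces is~\cite{BH}. A finitely supported probability measure on a Hadamard space has a barycenter, which lies in every closed convex set containing the support. The barycenter map is $1$-Lipschitz for the Wasserstein $1$-distance~\cite[Section 6]{Stu03}. In particular, if $\mu,\mu'$ are supported in a common set of diameter $D$, then their barycenters are at distance at most $D\norm{\mu-\mu'}_{\ell^1}$.

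\subsection{Integral currents} Let $\Ib_m(X)$ denote the integral $m$-currents of Ambrosio--Kirchheim~\cite{AK00} in a Hadamard space $X$. We write $\norm{V}$ for the mass measure of a current $V$ and $\Mass(V)$ for its total mass. We use the following facts.
\begin{enumerate}[label=(I\arabic*)]
\item\label{I:closure} Mass is lower semicontinuous under weak convergence. A sequence in $\Ib_m(X)$ which is Cauchy in mass and has bounded boundary masses converges in mass to an element of $\Ib_m(X)$~\cite[Section 8]{AK00}.
\item\label{I:slice} Let $V\in\Ib_m(X)$, $m\geq 1$, and $\mu(t)=\norm{V}(B(x,t))$. For almost every $t$, the current $V\res B(x,t)$ is integral, and the slice $\partial(V\res B(x,t))-(\partial V)\res B(x,t)$ has mass at most $\mu'(t)$~\cite[Section 5]{AK00}.
\item\label{I:area} If $V\in \Ib_m(X)$ and $\phi:\spt V\to X$ is Lipschitz, then $\Mass(\phi_\#V)\leq C_m\int J\phi\,d\norm{V}$. Here $J\phi$ is the Jacobian of the metric differential of $\phi$ on the approximate tangent spaces. This follows from the area formula and~\cite[Section 9]{AK00}.
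\item\label{I:homotopy} Let $Z$ be an $m$-cycle with bounded support. Suppose that a Lipschitz map $\phi:\spt Z\to X$ moves points by at most $R$ and is locally $\Lambda$-Lipschitz, $\Lambda\geq 1$. Then the geodesic homotopy gives $S\in\Ib_{m+1}(X)$ with $\partial S=Z-\phi_\#Z$ and $\Mass(S)\leq C_mR\Lambda^m\Mass(Z)$~\cite[Section 2]{Wen05}.
\item\label{I:cone} For $a\in X$, the geodesic cone $c_a$ is an additive operator on boundedly supported integral currents. If $V\in\Ib_m(X)$ is supported in $B(a,R)$, then $\Mass(c_aV)\leq C_mR\,\Mass(V)$. Further, $\partial c_aV=V-c_a\partial V$ when $m\geq 1$, and $\partial c_aV=V-\epsilon(V)[a]$ when $m=0$, where $\epsilon(V)\in\Zb$ is the total multiplicity~\cite[Section 2]{Wen05}.
\item\label{I:Euclid} For $m\geq 1$, we have $\FV_{m+1}(v)\leq C_mv^{1+1/m}$~\cite{Wen05}. If $X$ has asymptotic rank at most $m$, then $\FV_{m+1}(v)=o(v^{1+1/m})$ as $v\to\infty$~\cite{Wen11}.
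\end{enumerate}

\subsection{Thick currents} The next lemma is a variant of a standard argument, see~\cite[Section 10]{AK00} and~\cite{Wen11}.

\begin{lemma}\label{lem:thick}
For $m\geq 2$ there exist $c>0$ and $t_0\in(0,1/2)$ such that: if $X$ is a Hadamard space and $V\in\Ib_m(X)$, then $V=V'+\partial S$ where $S\in \Ib_{m+1}(X)$,
$$
\Mass(V')+\Mass(S)\leq\Mass(V),
$$
and $\norm{V'}(B(x,t))\geq ct^m$ whenever $x\in\spt V'$, $t\leq t_0$, and $t<\dist(x,\spt\partial V)$.
\end{lemma}

\begin{proof}
By~\ref{I:closure}, the set $\{S\in\Ib_{m+1}(X):\Mass(V-\partial S)\leq\Mass(V)\}$ is complete in the mass distance, and $S\mapsto\Mass(V-\partial S)$ is lower semicontinuous on it. Ekeland's variational principle gives $S$ such that $V':=V-\partial S$ satisfies $\Mass(V')+\Mass(S)\leq\Mass(V)$ and
\begin{equation}\label{eqn:Ekeland}
\Mass(V')\leq\Mass(V'-\partial R)+\Mass(R)\quad\text{for all } R\in\Ib_{m+1}(X).
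\end{equation}
Fix $x\in\spt V'$ and let $\mu(t)=\norm{V'}(B(x,t))$. By~\ref{I:slice} and~\ref{I:Euclid}, for almost every $t<\dist(x,\spt\partial V)$ the cycle $\partial(V'\res B(x,t))$ has a filling $U$ with $\Mass(U)\leq C_m\mu'(t)^{m/(m-1)}$. After projecting to the ball, we may assume that $\spt U\subset B(x,t)$. Taking $R=c_x(V'\res B(x,t)-U)$ in Equation~\eqref{eqn:Ekeland} yields
$$
\mu(t)\leq\Mass(U)+C_mt\,(\mu(t)+\Mass(U)).
$$
So $\mu(t)\leq 3\Mass(U)$ when $t\leq t_0$ and $t_0$ is small. Hence $(\mu^{1/m})'$ is bounded below almost everywhere, and the lemma follows by integration.
\end{proof}

In particular, if $V$ is a cycle, then $\spt V'$ is compact, and there is a set of at most $C_m\Mass(V)$ points of $\spt V'$ such that every point of $\spt V'$ is at distance less than $1$ from one of them.

\section{An upper bound in the hyperbolic case}\label{sec:hyperbolic}

In this section we prove Theorem~\ref{thm:hyperbolic}. Fix $k\geq 2$ and a $\delta$-hyperbolic Hadamard space $X$. As in~\cite{WZ24}, it is enough to remove a fixed fraction of a cycle at controlled cost.

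\begin{proposition}\label{prop:halving}
There exists $C=C(k,\delta)$ such that: if $Z$ is a $k$-cycle with compact support $K$, and every point of $K$ is at distance less than $1$ from a set $A\subset K$ with $n$ elements, then $Z=Z_1+\partial S$ where
$$
\Mass(Z_1)\leq\frac12\Mass(Z)\quad\text{and}\quad\Mass(S)\leq C\log\log(n+e^e)\,\Mass(Z).
$$
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:hyperbolic} assuming the proposition]
Let $Z_0$ be a cycle of mass at most $v$. Alternating Lemma~\ref{lem:thick} and Proposition~\ref{prop:halving} gives $Z_i=Z_{i+1}+\partial S_i$ with $\Mass(Z_i)\leq 2^{-i}v$ and $\Mass(S_i)\leq C'2^{-i}v\log\log(v+e^e)$, where $C'=C'(k,\delta)$. By~\ref{I:closure}, $\sum S_i$ is an integral filling of $Z_0$.
\end{proof}

It remains to prove the proposition. Fix $o\in X$ and let $r=\dist(o,\cdot)$. Let $\sigma_x$ be the unit speed geodesic from $o$ to $x$, with $\sigma_x(t):=o$ for $t\leq 0$. Let $D:=4\delta+2$. The next lemma is the coarse form of the expansion property.

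\begin{lemma}\label{lem:expansion}
Suppose $\ell\geq 2$ and $x,y$ are joined by a path of length at most $\ell$ in $\{r\geq R\}$. Then $\dist(\sigma_x(t),\sigma_y(t))\leq D$ for all $t\leq R-D\log\ell$.
\end{lemma}

\begin{proof}
We may assume $t>0$. By~\cite[Proposition III.H.1.6]{BH}, every point of $[x,y]$ is within $\delta\log_2\ell+1$ of the path. Since $D\log\ell>\delta\log_2\ell+1+\delta$, the point $\sigma_x(t)$ is at distance more than $\delta$ from $[x,y]$. So it is within $\delta$ of $[o,y]$, and hence within $2\delta$ of $\sigma_y(t)$.
\end{proof}

Let $\eta\in(0,1)$ be a constant, to be chosen in terms of $k$ and $\delta$. Set
$$
\Lambda:=\log(n+1),\qquad s:=\frac{24D\Lambda}{\eta},\qquad T:=2+D\log(2s).
$$
For an integer $j\geq 0$ let $K_j:=\{x\in K:\abs{r(x)-j}\leq 1\}$. We now straighten the map $x\mapsto\sigma_x(j-T)$ on $K_j$. The logarithmic loss in the partition of unity is familiar from Lipschitz extension theory~\cite{JLS86,LN05}.

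\begin{lemma}\label{lem:psi}
There are maps $\psi_j:K_j\to X$ such that $\dist(\psi_j(x),\sigma_x(j-T))\leq D$ for all $x\in K_j$, and
$$
\dist(\psi_j(x),\psi_j(y))\leq\eta\dist(x,y)
$$
whenever $x,y\in K_j$ and $\dist(x,y)\leq 1$.
\end{lemma}

\begin{proof}
Let $\rho(x,a)\in[0,\infty]$ be the infimal length of a path from $x$ to $a$ in $\{r\geq j-2\}$. For $x\in K_j$ and $a\in A$ define
$$
w_a(x):=\max\left\{0,\ e^{\Lambda(2-\rho(x,a)/s)}-1\right\}.
$$
Some $a$ has $\rho(x,a)<1\leq s$, so $W(x):=\sum_aw_a(x)\geq e^\Lambda-1=n$. Let $\mu_a(x):=w_a(x)/W(x)$, and let $\psi_j(x)$ be the barycenter of the points $\sigma_a(j-T)$ with weights $\mu_a(x)$. If $w_a(x)>0$, then $\rho(x,a)<2s$. So Lemma~\ref{lem:expansion} places $\sigma_a(j-T)$ in $B(\sigma_x(j-T),D)$, and the first assertion follows.

Now suppose $\dist(x,y)\leq 1$. Then $\rho(x,y)=\dist(x,y)$, so $\log(1+w_a)$ changes by at most $\frac{\Lambda}{s}\dist(x,y)\leq 1$ between $x$ and $y$. Hence
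$$
\sum_a\abs{w_a(x)-w_a(y)}\leq\frac{2\Lambda}{s}\dist(x,y)\,(W(x)+n)\leq\frac{4\Lambda}{s}\dist(x,y)\,W(x),
$$
and so $\sum_a\abs{\mu_a(x)-\mu_a(y)}\leq\frac{8\Lambda}{s}\dist(x,y)$. By Lemma~\ref{lem:expansion}, the two measures are supported in a common set of diameter at most $3D$. The second assertion follows from the choice of $s$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:halving}]
For $x\in K$ with $j\leq r(x)\leq j+1$, let $\phi(x)$ be the point dividing the geodesic $[\psi_j(x),\psi_{j+1}(x)]$ at the fraction $r(x)-j$. This geodesic has length at most $2D+1$. So $\phi$ moves points by at most $T+3D+2$. Further, when $\dist(x,y)\leq 1$,
\begin{equation}\label{eqn:phi}
\dist(\phi(x),\phi(y))\leq(2D+1)\abs{r(x)-r(y)}+\eta\dist(x,y).
\end{equation}
Indeed, if $r(x)$ and $r(y)$ l\hspace{0pt}ie in a common interval $[j,j+1]$, this follows from Lemma~\ref{lem:psi} and convexity of the distance. If instead $r(x)\leq j\leq r(y)$, compare $\phi(x)$ with $\psi_j(x)$ and $\phi(y)$ with $\psi_j(y)$.

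By Equation~\eqref{eqn:phi}, the metric differential of $\phi$ has norm at most $2D+2$, and it has norm at most $\eta$ on the kernel of $dr$. This kernel has codimension at most one, so $J\phi\leq C_k(2D+2)\eta^{k-1}$. Since $k\geq 2$, by~\ref{I:area} we can choose $\eta$ so that $Z_1:=\phi_\#Z$ has mass at most $\Mass(Z)/2$. Then $T\leq C\log\log(n+e^e)$, and~\ref{I:homotopy} provides $S$.
\end{proof}

\section{An upper bound in any rank}\label{sec:any rank}

In this section we prove Theorem~\ref{thm:any rank}. We cut a filling into cells and refill the cells using Wenger's inequality, in the spirit of the Federer--Fleming arguments in~\cite{LSU,Pet26}. In place of a bound on the dimension we use the region growing technique of Leighton--Rao~\cite{LR99}. Throughout the section $k\geq 2$ and $X$ is a Hadamard space.

\subsection{Cutting a family of currents}

\begin{lemma}\label{lem:cut}
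Let $A\subset X$ be a set with $n$ elements and let $\Lambda=\log(n+1)$. Suppose $m\geq 1$ and $\mathcal{F}_1,\mathcal{F}_2$ are finite families in $\Ib_m(X)$ supported in $\bigcup_{a\in A}B(a,2)$. Then there are disjoint Borel sets $P_a\subset B(a,3)$ covering $\bigcup_{a\in A}B(a,2)$ such that, for $i=1,2$, the currents $V\res P_a$ with $V\in\mathcal{F}_i$ are integral and
$$
\sum_{V\in\mathcal{F}_i}\sum_{a\in A}\Mass(\partial(V\res P_a))\leq\sum_{V\in\mathcal{F}_i}\Mass(\partial V)+8\Lambda\sum_{V\in\mathcal{F}_i}\Mass(V).
$$
\end{lemma}

\begin{proof}
Give each member of $\mathcal{F}_i$ the weight $(\sum_{V\in\mathcal{F}_i}\Mass(V))^{-1}$, ignoring a family of total mass zero. The weighted sum $\nu$ of all the mass measures has total mass at most $2$.

Order $A$ and construct the sets $P_a$ one at a time. Let $E$ be the complement of the sets already constructed, and let
$$
\mu(t):=\nu(E\cap B(a,t))+2/n.
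$$
Then $\mu$ is nondecreasing and $\mu(3)\leq(n+1)\mu(2)$. So $\mu'(t)\leq\Lambda\mu(t)$ on a subset of $(2,3)$ of positive measure. Choose $t$ in this subset such that~\ref{I:slice} applies to all the currents $V\res E$, and let $P_a:=E\cap B(a,t)$. The slices created at this step have total weighted mass at most $\Lambda(\nu(P_a)+2/n)$. Summing over $a$ gives at most $4\Lambda$. Each slice appears in two boundaries, and the lemma follows.
\end{proof}

\begin{proposition}\label{prop:refill}
There exists $C_*=C_*(k)\geq 2$ such that: if $v\geq 2$ and
$$
C_*(\log v)^{k+1}\FV_{k+1}(C_*)\leq 1,
$$
then $\FV_{k+1}(v)\leq C_*v(\log v)^k$.
\end{proposition}

\begin{proof}
Let $Z$ be a nonzero $k$-cycle of mass at most $v$. By Lemma~\ref{lem:thick}, at an extra cost of at most $v$ we may assume that $\spt Z$ is covered by at most $C_kv$ unit balls. Choose a filling $V$ with $\Mass(V)\leq\Fill(Z)+1\leq C_kv^2$. By Lemma~\ref{lem:thick} again, we may assume that $V$ satisfies the lower density bound away from $\spt Z$. Then $\spt V$ is covered by balls $B(a,2)$, $a\in A$, where $n:=\#A\leq C_kv^2$. So $\Lambda:=\log(n+1)\leq C_k\log v$.

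We choose partitions $(P^m_a)_{a\in A}$ for $m=k+1,k,\dots,0$ in turn, and define
\begin{align*}
V_{a_0}&:=V\res P^{k+1}_{a_0}, & V_{a_0\dots a_j}&:=(\partial V_{a_0\dots a_{j-1}})\res P^{k+1-j}_{a_j},\\
Z_{a_0}&:=Z\res P^{k}_{a_0}, & Z_{a_0\dots a_j}&:=(\partial Z_{a_0\dots a_{j-1}})\res P^{k-j}_{a_j}.
\end{align*}
For $m\geq 1$, the partition $P^m$ comes from Lemma~\ref{lem:cut}, applied to the two families of $m$-currents being cut. We take $P^0=P^1$. Every current being cut, other than $V$, is a cycle. Therefore
\begin{equation}\label{eqn:masses}
\sum_{\mathbf{a}\in A^{j+1}}\Mass(Z_{\mathbf{a}})\leq(8\Lambda)^jv,\qquad
\sum_{\mathbf{a}\in A^{k+2}}\abs{\epsilon(V_{\mathbf{a}})}\leq(8\Lambda)^k\big(v+8\Lambda\Mass(V)\big).
\end{equation}
Also, $Z_{\mathbf{a}}$ and $V_{\mathbf{a}}$ are supported in $\bigcap_iB(a_i,3)$.

Restriction and boundary are additive, and $\partial\partial=0$. This gives the following rules for summing over one index.
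\begin{itemize}
\item Summing $Z_{a_0\dots a_j}$ over $a_j$ gives $\partial Z_{a_0\dots a_{j-1}}$ (or $Z$ when $j=0$). Summing over any other index gives zero.
\item Summing $\epsilon(V_{a_0\dots a_{k+1}})$ over $a_0$ gives $\epsilon(Z_{a_1\dots a_{k+1}})$. Summing over any other index gives zero.
\end{itemize}

For $\mathbf{a}=(a_0,\dots,a_j)$, let $c_{\mathbf{a}}:=c_{a_0}\cdots c_{a_j}$, and let $\Delta_{\mathbf{a}}:=c_{a_0}\cdots c_{a_{j-1}}[a_j]$ be the iterated geodesic simplex. Set $Y_0:=Z$ and
$$
Y_j:=\sum_{\mathbf{a}\in A^{j}}c_{\mathbf{a}}\partial Z_{\mathbf{a}}\quad(1\leq j\leq k),\qquad Y_{k+1}:=\sum_{\mathbf{a}\in A^{k+1}}\epsilon(Z_{\mathbf{a}})\Delta_{\mathbf{a}}.
$$
By~\ref{I:cone}, the boundary of $c_{\mathbf{a}}Z_{\mathbf{a}}$ is an alternating sum of terms in which one cone is omitted, together with a final term involving $\partial Z_{\mathbf{a}}$ or $\epsilon(Z_{\mathbf{a}})$. So the first rule gives
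$$
\partial\sum_{\mathbf{a}\in A^{j+1}}c_{\mathbf{a}}Z_{\mathbf{a}}=(-1)^j(Y_j-Y_{j+1})\qquad(0\leq j\leq k).
$$
Likewise $\partial\Delta_{\mathbf{a}}$ is the alternating sum of the faces of $\Delta_{\mathbf{a}}$, so the second rule gives
$$
Y_{k+1}=\sum_{\mathbf{a}\in A^{k+2}}\epsilon(V_{\mathbf{a}})\,\partial\Delta_{\mathbf{a}}.
$$
In every nonzero term, the cones are taken inside a ball of radius $3$. In particular, $\Mass(\partial\Delta_{\mathbf{a}})\leq C_k$. Using Equation~\eqref{eqn:masses}, we conclude that
$$
\Fill(Z)\leq C_k\Lambda^kv+C_k\Lambda^{k+1}\FV_{k+1}(C_k)\,\big(v+\Fill(Z)+1\big).
$$
If $C_*$ is large enough, the hypothesis makes the coefficient of $\Fill(Z)$ on the right at most $1/2$. This proves the proposition.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:any rank}} Define $\varepsilon(s):=\FV_{k+1}(s^k)/s^{k+1}$. Multiply the metric of $X$ by $C_*^{1/k}/s$ and apply Proposition~\ref{prop:refill} with $v=C_*t^k$. We obtain $K=K(k)$ such that, for all $s>0$ and $t\geq 2$,
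\begin{equation}\label{eqn:bootstrap}
K(\log t)^{k+1}\varepsilon(s)\leq 1\quad\Longrightarrow\quad\varepsilon(ts)\leq\frac{K(\log t)^k}{t}.
\end{equation}
Now suppose that $X$ has asymptotic rank at most $k$. Then $\varepsilon(s)\to 0$ as $s\to\infty$ by~\ref{I:Euclid}. Fix $t_0\geq e$ such that $K(\log t)^{k+1}\leq t^{1/6}$ for all $t\geq t_0$. Then fix $s_0$ with $K(2\log t_0)^{k+1}\varepsilon(s_0)\leq 1$.

\medskip

\noindent\textbf{Claim:} $\varepsilon(ts_0)\leq t^{-1/3}$ for all $t\geq t_0$.

\medskip

For $t\leq t_0^2$ this follows from Equation~\eqref{eqn:bootstrap} with $s=s_0$. If it holds for some $t\geq t_0$, then Equation~\eqref{eqn:bootstrap} with $s=ts_0$ gives $\varepsilon(t^2s_0)\leq t^{-5/6}$, so it holds for $t^2$. The claim follows.

For $R$ large, the claim allows us to apply Equation~\eqref{eqn:bootstrap} with $s=(\log R)^{3k+4}$ and $t=R/s$. This gives $\varepsilon(R)\leq K(\log R)^{4k+4}/R$. With this improved bound we may instead take $s=(\log R)^{k+2}$. Hence $\varepsilon(R)\leq K(\log R)^{2k+2}/R$ for all large $R$, which is the assertion of the theorem. \qed

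\section{Busemann functions as vectors in a Hilbert space}\label{sec:Hilbert}

In this section we describe the fiber of our bundle. Fix $k\geq 2$. Let $(\Hb,g)$ be real hyperbolic $k$-space in the ball model, let $\Sb=\Sb^{k-1}$ be its boundary, and let $G$ be its group of orientation preserving isometries.

\begin{proposition}\label{prop:Hilbert}
There exist a separable Hilbert space $\Hc$, an affine isometric action of $G$ on $\Hc$, and a smooth equivariant map $\beta:\Hb\to\Hc$, $x\mapsto\beta_x$, with $\beta_0=0$ and the following properties:
\begin{enumerate}
\item\label{H:sqrt} $\norm{\beta_x-\beta_y}^2\leq 2\dist(x,y)$ for all $x,y\in\Hb$.
\item\label{H:form} There is a bounded $G$-invariant $k$-form $\Omega$ on $\Hc$ with constant coefficients such that $\beta^*\Omega$ is a nonzero multiple of the volume form.
\item\label{H:majorant} If $L\geq 1$, $z,z'\in\Hb$, and $f(y)=\ip{\beta_y,\beta_z-\beta_{z'}}$, then there is a $C^2$ function $u:\Hb\to\Rb$ with
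$$
f\leq u\leq f+4L,\qquad\abs{du}\leq 6,\qquad\Hess u\leq\frac{8}{L}\,g.
$$
\end{enumerate}
\end{proposition}

The action and property~\eqref{H:sqrt} are classical, compare~\cite{FH74}. The use of a calibration on a space of functions on the boundary goes back to Besson--Courtois--Gallot~\cite{BCG95}. The rest of the section gives the proof.

\subsection{The Hilbert space} Let $\nu_0$ be the round probability measure on $\Sb$, and let $\nu_x:=\gamma_*\nu_0$ when $x=\gamma 0$. For a smooth signed measure $\nu$ on $\Sb$ define
$$
U^\nu(\xi):=\int_{\Sb}\log\abs{\xi-\zeta}^2\,d\nu(\zeta).
$$
If $Y$ is a spherical harmonic of degree $j\geq 1$, then $U^{Y\nu_0}=-Y/\kappa_j$, where
$$
\kappa_j=\frac{\Gamma(j+k-1)}{\Gamma(j)\Gamma(k-1)}\asymp j^{k-1},
$$
see for instance~\cite{Bec93}. Let $\Hc$ be the Sobolev space $H^{(k-1)/2}(\Sb)$ modulo constants, with the norm $\norm{f}^2=\sum_{j\geq 1}\kappa_j\norm{f_j}^2_{L^2(\nu_0)}$. Here $f=\sum f_j$ is the expansion in spherical harmonics. When $\nu$ has total mass zero,
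\begin{equation}\label{eqn:pairing}
\ip{f,U^\nu}=-\int f\,d\nu.
\end{equation}
For $\gamma\in G$ we have $\abs{\gamma\xi-\gamma\zeta}^2=\abs{\gamma'(\xi)}\abs{\gamma'(\zeta)}\abs{\xi-\zeta}^2$. So if $\nu$ has total mass zero, then $U^{\gamma_*\nu}=U^\nu\circ\gamma^{-1}$ modulo constants. By Equation~\eqref{eqn:pairing} and density, $f\mapsto f\circ\gamma^{-1}$ is an isometry of $\Hc$.

Let $\beta_x(\xi):=\log\frac{\abs{x-\xi}^2}{1-\abs{x}^2}$ be the Busemann function of $\xi$ evaluated at $x$. The cocycle identity $\beta_{\gamma x}=\beta_x\circ\gamma^{-1}+\beta_{\gamma 0}$ shows that $\gamma\cdot f:=f\circ\gamma^{-1}+\beta_{\gamma 0}$ is an affine isometric action for which $\beta$ is equivariant. The formula for $\abs{\gamma\xi-\gamma\zeta}^2$ also gives $U^{\nu_x}=\beta_x$ modulo constants. Hence
\begin{equation}\label{eqn:Poisson}
\ip{f,\beta_z-\beta_{z'}}=\iint\big(f(\xi')-f(\xi)\big)\,d\nu_z(\xi)\,d\nu_{z'}(\xi').
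\end{equation}
Since Busemann functions are $1$-Lipschitz, taking $f=\beta_z-\beta_{z'}$ proves~\eqref{H:sqrt}.

\subsection{The calibration} For smooth functions $f_1,\dots,f_k$ on $\Sb$, with harmonic extensions $\tilde f_i$ to the Euclidean unit ball $B$, let
$$
\Omega(f_1,\dots,f_k):=\int_{\Sb}f_1\,df_2\wedge\dots\wedge df_k=\int_Bd\tilde f_1\wedge\dots\wedge d\tilde f_k.
$$
This form is alternating, vanishes when some $f_i$ is constant, and is invariant under orientation preserving diffeomorphisms of $\Sb$. Harmonic extension maps $H^{(k-1)/2}(\Sb)$ boundedly into $H^{k/2}(B)$, which embeds in $W^{1,k}(B)$. So by H\"older's inequality $\Omega$ extends to a bounded form on $\Hc$. The derivative of $\beta$ at $0$ sends the $i$th coordinate vector to the function $-2\xi_i$, and $\Omega(\xi_1,\dots,\xi_k)=\vol(B)\neq 0$. By equivariance, this proves~\eqref{H:form}.

\subsection{The majorants} Fix $\xi\neq\xi'$ in $\Sb$. Let $a,a'$ be Busemann functions of $\xi,\xi'$, normalized so that $a+a'=0$ on the geodesic from $\xi$ to $\xi'$. Let
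$$
h:=\frac{a+a'}{2}\geq 0\quad\text{and}\quad\tau:=\frac{a'-a}{2}.
$$
In the upper half-space model with $\xi=\infty$ and $\xi'=0$ we have $\tau(y)=\log\abs{y}$ and $h(y)=\log(\abs{y}/y_k)$. So $\abs{d\tau}=e^{-h}$ and $\abs{dh}\leq 1$. Since $\Hess a=g-da^2$, and similarly for $a'$, we have
$$
\abs{\Hess\tau}\leq\Hess h\leq g\quad\text{and}\quad\Hess\tau=-2\,dh\,d\tau\leq 2e^{-h}g
$$
as quadratic forms.

Let $\psi(h):=2Le^{-h/L}$, so that $-2\leq\psi'<0$ and $\psi''\leq 2/L$. Then
$$
\Hess(\tau+\psi(h))\leq\Hess\tau+\psi'(h)\Hess h+\frac{2}{L}g.
$$
Where $\psi'(h)\leq-1$, the first two terms have non-positive sum. Elsewhere $e^{-h}<2^{-L}\leq 1/L$, so their sum is at most $\frac2Lg$. Thus $\Hess(\tau+\psi(h))\leq\frac4Lg$ everywhere.

The function $y\mapsto\beta_y(\xi')-\beta_y(\xi)$ differs from $2\tau$ by a constant. So adding $2\psi(h)$ to it produces a majorant satisfying the three bounds in~\eqref{H:majorant}. By Equation~\eqref{eqn:Poisson}, averaging these majorants against $\nu_z\otimes\nu_{z'}$ proves~\eqref{H:majorant}. Differentiation under the integral is justified because the first two derivatives are uniformly bounded. \qed

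\section{A cone with two rates of expansion}\label{sec:cone}

In this section we construct the ambient Hadamard space. Fix, once and for all, a smooth convex function $A:[0,\infty)\to\Rb$ with $A(r)=r$ for $r\leq 1$ and $A''(r)=e^r$ for $r\geq 2$. Then $A(r)$ is comparable to $\sinh r$, and there is a universal constant $C_0$ such that
\begin{equation}\label{eqn:A}
r\leq A,\qquad r\leq AA',\qquad 0\leq\frac{rA'}{A}-1\leq C_0\sqrt{AA'}.
\end{equation}
(For $r\leq 1$ the middle term of the last estimate vanishes. For $r\geq 1$ it is at most $A'$, and $A'/A$ is bounded.)

Fix $k\geq 2$ and an integer $T\geq 1$, and set
$$
L:=TA(T)^2,\qquad\lambda:=(LT^3)^{-1/2},\qquad g_0:=L^{-2}g.
$$
We write $\abs{\cdot}_0$ for norms with respect to $g_0$. The following lemma is the congruence subgroup argument of Buser--Sarnak~\cite{BS94}.

\begin{lemma}\label{lem:manifold}
There is a cocompact lattice $\Gamma<G$ such that $\dist(x,\gamma x)\geq 2\pi L$ for all $x\in\Hb$ and all nontrivial $\gamma\in\Gamma$, and $N:=\Gamma\backslash\Hb$ has hyperbolic volume at most $e^{C_kL}$.
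\end{lemma}

\begin{proof}
Let $\Gamma_0<G$ be the cocompact lattice of $\Zb[\sqrt2]$-points associated to the form $x_1^2+\dots+x_k^2-\sqrt2x_{k+1}^2$. Its principal congruence subgroup $\Gamma(\ell)$ of level $\ell\in\mathbb{N}$ is normal and has index at most $\ell^{2(k+1)^2}$. If $\gamma\in\Gamma(\ell)$ is nontrivial, then $\gamma-1$ has a nonzero entry in $\ell\,\Zb[\sqrt2]$. The Galois conjugate of this entry is bounded, since the conjugate form is definite. So the entry has absolute value at least $\ell^2/C_k$, and $\dist(0,\gamma0)\geq 2\log\ell-C_k$. By normality and cocompactness, the same bound holds at every point of $\Hb$ after increasing $C_k$. Now take $\ell=\lceil e^{\pi L+C_k}\rceil$.
\end{proof}

Let $E:=\Gamma\backslash(\Hb\times\Hc)$. Give $(0,\infty)\times E$ the Riemannian metric
\begin{equation}\label{eqn:metric}
dr^2+A(r)^2g_0+\lambda^2r^2\norm{db}^2,
\end{equation}
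where $b$ is the coordinate on $\Hc$. Its metric completion $\Xc$ is obtained by adding one point $o$ at $r=0$, and $r$ is the distance to $o$. We write $[r,x,b]$ for the point of $\Xc$ represented by $(r,x,b)\in(0,\infty)\times\Hb\times\Hc$.

In the same way, let $Y$ and $\hat Y$ be the completions of $(0,\infty)\times N$ in the metrics $dr^2+A(r)^2g_0$ and $dr^2+\sinh^2(r)g_0$. The identity map $Y\to\hat Y$ is biLipschitz with a universal constant. In the coordinate $t=e^{-r}$, their ends are model examples of the expanding metrics in~\cite[Theorem 1.1]{WZ24}. The fibers of $\Xc\to Y$, in contrast, expand only linearly.

\begin{proposition}\label{prop:CAT0}
$\Xc$ is a Hadamard space and $\hat Y$ is ${\rm CAT}(-1)$.
\end{proposition}

\begin{proof}
Give $E$ the metric $g_0+\lambda^2\norm{db}^2$. It is the quotient of a Hadamard space by a group whose nontrivial elements move every point by at least $2\pi$. So triangles of perimeter less than $2\pi$ lift isometrically, and $E$ is CAT(1). The same holds for $(N,g_0)$. By Berestovskii's theorem~\cite[Theorem II.3.14]{BH}, $\hat Y$ is ${\rm CAT}(-1)$ and the Euclidean cone over $E$ is CAT(0). A neighborhood of $o$ in $\Xc$ is isometric to a neighborhood of the vertex in that cone.

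Since $A$ is convex and increasing, $Y\setminus\{o\}$ has non-positive curvature and $r$ is a convex function on it~\cite{BO69}. Over a small closed convex ball $B\subset Y\setminus\{o\}$, the metric~\eqref{eqn:metric} is the warped product $B\times_{\lambda r}\Hc$. This is CAT(0) by~\cite{AB98}. (Alternatively, any finite subset lies in an isometrically embedded $B\times_{\lambda r}P$ with $P\subset\Hc$ a finite dimensional affine subspace, to which~\cite{BO69} applies.)

So $\Xc$ is complete, locally CAT(0), and contractible. The Cartan--Hadamard theorem~\cite[Theorem II.4.1]{BH} implies that it is CAT(0).
\end{proof}

\section{A convex set with bounded fibers}\label{sec:convex}

In this section we find a convex subset of $\Xc$ which contains the section $b=\beta_x$ and is coarsely the same as the base. The construction was suggested by Monod--Py's study of convex hulls of equivariant embeddings in infinite dimensional hyperbolic space~\cite{MP14}. Let $\hat Y_T$ be the closed ball of radius $T$ about the vertex of $\hat Y$.

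\begin{proposition}\label{prop:convex}
There is a compact convex set $X_T\subset\Xc$ such that:
\begin{enumerate}
\item $X_T$ contains $o$ and all the points $[r,x,\beta_x]$ with $0<r\leq T$.
\item The projection $[r,x,b]\mapsto(r,\Gamma x)$ maps $X_T$ onto $\hat Y_T$ and is a quasi-isometry, with constants independent of $k$ and $T$.
\end{enumerate}
\end{proposition}

We define $X_T$ by a family of inequalities. Call a triple $(q,u,M)$ \emph{admissible} if $q\in\Hc$, $M>0$, and $u:\Hb\to\Rb$ is a $C^2$ function with
$$
u(y)\geq\ip{\beta_y,q}\ \text{ for all } y\in\Hb,\qquad\abs{du}_0\leq M,\qquad\Hess u\leq Mg_0.
$$
Let $C_1:=C_0+1$ and $\Psi(r):=r+r^2$. Let $\mathcal{C}\subset\Hc$ be the closed convex hull of $\beta(\Hb)$. Then $X_T$ consists of $o$ and the points $[r,x,b]$ such that $0<r\leq T$, $b\in\mathcal{C}$, and
\begin{equation}\label{eqn:constraint}
r\big(\ip{b,q}-u(x)\big)\leq C_1M\big(\Psi(T)-\Psi(r)\big)
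\end{equation}
for every admissible triple. Since $\beta$ is equivariant, $G$ permutes the functions $(x,b)\mapsto\ip{b,q}-u(x)$ that come from admissible triples with a given $M$. So $X_T$ is well defined. It is closed and satisfies part (1) of the proposition.

\subsection{Convexity}

\begin{lemma}
$X_T$ is convex.
\end{lemma}

\begin{proof}
The conditions defining $X_T$ are preserved when $r$ is decreased. So $X_T$ contains every geodesic through $o$ whose endpoints are in $X_T$.

Consider any other geodesic with endpoints in $X_T$, and lift it to a curve $(r,x,b)$ in $(0,\infty)\times\Hb\times\Hc$. Balls are convex, so $r\leq T$ along the curve. The geodesic equations are
$$
r''=AA'\abs{x'}_0^2+\lambda^2r\norm{b'}^2,\qquad\frac{D}{dt}(A^2x')=0,\qquad(r^2b')'=0,
$$
where $A$ and $A'$ are evaluated at $r$. The last equation shows that $b$ moves monotonically along a line segment, so $b$ stays in $\mathcal{C}$.

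Fix an admissible triple and let $W:=\ip{b,q}-u(x)$. Using $(rW)''=r''W+\frac1r(r^2W')'$ and the last two geodesic equations, we find
$$
(rW)''=r''W-r\Hess u(x',x')+2\left(\frac{rA'}{A}-1\right)r'\,du(x').
$$
The first geodesic equation gives $AA'\abs{x'}_0^2\leq r''$. So by Equation~\eqref{eqn:A},
$$
(rW)''\geq r''W-Mr''-2C_0M\abs{r'}\sqrt{r''}\geq r''W-C_1M\big(r''+(r')^2\big).
$$
On the other hand $(\Psi(r))''\geq r''+(r')^2$. Hence $\Phi:=rW+C_1M\Psi(r)$ satisfies
$$
\Phi''\geq r''W.
$$
Equation~\eqref{eqn:constraint} says that $\Phi\leq C_1M\Psi(T)$, and this holds at the two endpoints. On an interval where it fails we have $W>0$, so $\Phi$ is convex there. By the maximum principle there is no such interval.
\end{proof}

\subsection{The fibers}

\begin{lemma}\label{lem:fibers}
If $[r,x,b]\in X_T$, then $\lambda r\norm{b-\beta_x}\leq\sqrt{20C_1}$.
\end{lemma}

\begin{proof}
Fix $z\in\Hb$ and let $q=\beta_z-\beta_x$. Proposition~\ref{prop:Hilbert}\eqref{H:majorant} provides $u$ such that $(q,u,8L)$ is admissible and $u(x)\leq\ip{\beta_x,q}+4L$. By Equation~\eqref{eqn:constraint},
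$$
r\ip{b-\beta_x,\beta_z-\beta_x}\leq 4LT+8C_1L\Psi(T)\leq 20C_1LT^2.
$$
This holds for every $z$. Since $b\in\mathcal{C}$, we may replace $\beta_z$ by $b$. Thus
\begin{equation*}
\lambda^2r^2\norm{b-\beta_x}^2\leq 20C_1\lambda^2LT^3=20C_1.\qedhere
\end{equation*}
\end{proof}

\begin{lemma}
Part (2) of Proposition~\ref{prop:convex} holds.
\end{lemma}

\begin{proof}
We may use the metric of $Y$ in place of that of $\hat Y$. The projection $\Xc\to Y$ is $1$-Lipschitz. So by Lemma~\ref{lem:fibers}, it suffices to show that if $p=[r,x,\beta_x]$ and $p'=[r',x',\beta_{x'}]$ are in $X_T$, and their projections are joined by a path of length $\ell$ in $Y$, then $\dist(p,p')\leq\ell+3$.

First suppose that the path meets the vertex, or that its projection to $(N,g_0)$ has length at least $\pi$. Since $A(r)\geq r$, comparison with polar coordinates in the plane gives $\ell\geq r+r'\geq\dist(p,p')$.

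Otherwise, lift the path to $\Xc$, starting at $p$ and keeping $b=\beta_x$ constant. The lift has length $\ell$ and ends at $[r',y,\beta_x]$, where $y\in\Gamma x'$ and $\dist_{\Hb}(x,y)\leq\pi L$. By Proposition~\ref{prop:Hilbert}\eqref{H:sqrt}, the distance from this point to $p'=[r',y,\beta_y]$ is at most $\lambda T\sqrt{2\pi L}\leq 3$.
\end{proof}

\subsection{Compactness} The next lemma completes the proof of Proposition~\ref{prop:convex}.

\begin{lemma}
$X_T$ is compact.
\end{lemma}

\begin{proof}
Fix $r_0>0$ and a compact set $F\subset\Hb$ with $\Gamma F=\Hb$. Since $X_T$ is closed and $\{r\leq r_0\}=B(o,r_0)$, it suffices to show that
$$
\mathcal{B}:=\{b:[r,x,b]\in X_T\text{ for some } r\geq r_0\text{ and } x\in F\}
$$
is relatively compact in $\Hc$. This set is bounded by Lemma~\ref{lem:fibers}.

Let $\Pi_j$ be the orthogonal projection of $\Hc$ onto the harmonics of degree greater than $j$. Fix $\epsilon>0$ and let
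$$
u(y):=\epsilon\big(1+\log\cosh\dist(0,y)\big).
$$
Then $\abs{du}\leq\epsilon$ and $\Hess u\leq\epsilon g$. We have $\norm{\Pi_j\beta_y}\leq\sqrt{2\dist(0,y)}$, and $\norm{\Pi_j\beta_y}\to 0$ locally uniformly in $y$. So there exists $j$ with $\norm{\Pi_j\beta_y}\leq u(y)$ for all $y\in\Hb$. Then $(q,u,\epsilon L^2)$ is admissible for every unit vector $q$ in the image of $\Pi_j$. By Equation~\eqref{eqn:constraint},
$$
\norm{\Pi_jb}\leq\max_Fu+\frac{C_1\epsilon L^2\Psi(T)}{r_0}\qquad\text{for all } b\in\mathcal{B}.
$$
The right hand side is a fixed multiple of $\epsilon$. So $\mathcal{B}$ is totally bounded.
\end{proof}

\section{Cycles which are hard to fill}\label{sec:example}

In this section we prove Theorem~\ref{thm:example}. Let $\iota:N\to X_T$ be the smooth embedding $\iota(\Gamma x)=[T,x,\beta_x]$, and let $Z_T:=\iota_\#[N]$.

\begin{proposition}\label{prop:hard}
For each $k\geq 2$ there exists $c>0$ such that: if $T,n\geq 1$ are integers and $V\in\Ib_{k+1}(X_T)$ has boundary $nZ_T$, then
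$$
\Mass(V)\geq c\,T\,\Mass(nZ_T).
$$
Moreover, $\Mass(Z_T)\leq\exp(e^{4T})$ when $T$ is sufficiently large.
\end{proposition}

\begin{proof}
By equivariance, the pullback of the Hilbert metric under $\beta$ is $a^2g$ for some $a=a(k)$. Our parameters satisfy $A(T)/L=\lambda T\leq 1$. So the metric induced by $\iota$ is $(1+a^2)(\lambda T)^2g$, and
\begin{equation}\label{eqn:mass of Z}
\Mass(Z_T)=(1+a^2)^{k/2}(\lambda T)^k\vol(N).
\end{equation}
Since $L=O(e^{3T})$, the ``moreover'' part follows from Lemma~\ref{lem:manifold}.

The form $\Omega$ in Proposition~\ref{prop:Hilbert} descends to a closed form on $\Xc\setminus\{o\}$. Fix a smooth function $\chi(r)$ with $\chi=0$ for $r\leq T/2$, $\chi(T)=1$, and $\abs{\chi'}\leq 4/T$. Let $\omega:=\chi\,\Omega$. By Equation~\eqref{eqn:metric}, the value of $d\omega=\chi'\,dr\wedge\Omega$ on any orthonormal frame is bounded by $C_kT^{-1}(\lambda T)^{-k}$. Stokes' formula then gives
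\begin{equation}\label{eqn:Stokes}
n\abs{\int_N\iota^*\omega}\leq C_kT^{-1}(\lambda T)^{-k}\,\Mass(V).
\end{equation}
By Proposition~\ref{prop:Hilbert}\eqref{H:form}, the integral on the left is a nonzero multiple of $\vol(N)$, with a factor depending only on $k$. Comparing with Equation~\eqref{eqn:mass of Z} proves the proposition.

Since $\Hc$ is infinite dimensional, we justify Equation~\eqref{eqn:Stokes}. Let $(\varphi_\alpha)$ be a finite smooth partition of unity on $N$, subordinate to embedded balls. Lift each ball to $\Hb$, so that $b$ becomes a coordinate over it. In this coordinate, let $\Omega_j$ be the pullback of $\Omega$ under the finite rank projection $1-\Pi_j$, and let $\omega_{\alpha,j}:=\varphi_\alpha\chi\,\Omega_j$.

On $X_T$, the form $\omega_{\alpha,j}$ is a finite sum of terms $f\,d\pi_1\wedge\dots\wedge d\pi_k$ with Lipschitz entries. So $\partial V(\omega_{\alpha,j})=V(d\omega_{\alpha,j})$ by the definition of the boundary. Further, $V$ is a countable sum of biLipschitz images of compact subsets of $\Rb^{k+1}$ with integer multiplicities, and the masses add~\cite[Theorem 4.5]{AK00}. These maps are differentiable almost everywhere in Hilbert charts. So $V(d\omega_{\alpha,j})$ is the integral against $\norm{V}$ of the values of $d\omega_{\alpha,j}$ on oriented orthonormal frames of the tangent planes. As $j\to\infty$, the forms $\omega_{\alpha,j}$ and their differentials converge boundedly on each frame to $\varphi_\alpha\omega$ and its differential. Applying dominated convergence and summing over $\alpha$ gives Equation~\eqref{eqn:Stokes}.
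\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:example}]
Write $X_{k,T}$, $\hat Y_{k,T}$, and $Z_{k,T}$ for the objects constructed above. Assign distinct integers in $[0,\infty)$ to the pairs $(k,T)$. Let $X$ be obtained from the ray $[0,\infty)$ by gluing the vertex of each $X_{k,T}$ to the corresponding integer. Construct $\hat X$ in the same way from the spaces $\hat Y_{k,T}$.

The pieces are compact, and a bounded set meets only finitely many of them. So $X$ and $\hat X$ are proper. By the gluing theorem~\cite[Chapter II.11]{BH}, $X$ is CAT(0) and $\hat X$ is ${\rm CAT}(-1)$. The projections in Proposition~\ref{prop:convex} preserve the distance to the vertex and are quasi-isometries with uniform constants. So they combine to a quasi-isometry $X\to\hat X$. This proves (1).

For (2), fix $k\geq 2$. Given $v$ large, let $T:=\lfloor\frac14\log\log v\rfloor$. Then $\Mass(Z_{k,T})\leq v$, so there is an integer $n\geq 1$ with $v/2\leq\Mass(nZ_{k,T})\leq v$. Collapsing the rest of $X$ to the vertex of $X_{k,T}$ is a $1$-Lipschitz retraction. So Proposition~\ref{prop:hard} also bounds the fillings of $nZ_{k,T}$ in $X$, and
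\begin{equation*}
\FV_{k+1}(v)\geq\Fill(nZ_{k,T})\geq\frac{c}{2}\,Tv\geq\frac{c}{16}\,v\log\log v.\qedhere
\end{equation*}
\end{proof}

\end{document}
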